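\documentclass[a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\newcommand{\rank}{\hbox{rank}\ }
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\F}{\mathbb F}
\newcommand{\pf}{\noindent{\em Proof }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}

\begin{document}

\title{Closed hyperbolic 3-manifolds of large volume with 2-generated fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
  \maketitle

We show in this article that a closed orientable hyperbolic 3-manifold with 2-generated fundamental group has Heegaard genus $2$ once its volume exceeds a universal constant. The rank of $\pi_1(M)$, that is the least size of a generating set, is a lower bound for the Heegaard genus $g(M)$. M. Boileau and H. Zieschang \cite{BZ} found Seifert manifolds of rank $2$ and genus $3$. M. Boileau and R. Weidmann \cite{BW} described the JSJ-decompositions of the manifolds of rank $2$ (see also \cite{MW}) and pointed out that no hyperbolic manifold of rank $2$ and larger genus is known. T. Li \cite{Li} has since constructed hyperbolic manifolds whose genus exceeds their rank, but his examples do not have rank $2$.

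In the positive direction, I. Agol proved that a closed hyperbolic manifold of rank $2$ and injectivity radius at least $\epsilon$ has genus $2$ if its volume is large in terms of $\epsilon$, see \cite[Theorem 9.2]{Sou}. A lower bound on the injectivity radius is also the standing hypothesis of the structure theory of I. Biringer and J. Souto \cite{BS}. For closed arithmetic manifolds M. Zevenbergen \cite{Ze} shows that rank and genus agree, with finitely many exceptions in each rank. Our main result needs neither hypothesis.

\begin{Theorem}\label{main} There is a constant $v_0$ such that every closed orientable hyperbolic 3-manifold $M$ with $\rank\pi_1(M)=2$ and $\vol(M)>v_0$ has Heegaard genus $2$.
\end{Theorem}

\begin{Remark} We do not settle the question for volume at most $v_0$, and our proof gives no value for $v_0$. It does confine the possible counterexamples to finitely many families.
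\end{Remark}

\begin{Corollary}\label{finite} There is a finite set of hyperbolic 3-manifolds of finite volume such that every closed orientable hyperbolic 3-manifold of rank $2$ and genus greater than $2$ belongs to this set or is a Dehn filling of one of its members.
\end{Corollary}

A closed hyperbolic manifold of rank $2$ is a 2-fold branched covering of a homotopy sphere \cite[Corollary 1]{BW}. For large volume we can also control the branching set.

\begin{Corollary}\label{bridge} A manifold as in Theorem~\ref{main} is a 2-fold covering of $\mathbb S^3$ branched along a 3-bridge link, and its fundamental group has a presentation with two generators and two relations.
\end{Corollary}

The first half of the proof of Theorem~\ref{main} applies to 2-generated subgroups of finite index and gives the following structure theorem.

\begin{Theorem}\label{structure} Let $M$ be a closed orientable hyperbolic 3-manifold with $\vol(M)>v_0$. If $\pi_1(M)$ has a 2-generated subgroup of finite index, then one of the following holds:
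\begin{enumerate}
\item $M$ has Heegaard genus $2$.
\item $M=V\cup W$, where $V$ is a handlebody of genus two whose fundamental group maps onto a group containing the given subgroup. The manifold $W$ is an $I$-bundle over a surface of Euler characteristic $-1$ with solid tori attached along its vertical boundary.
\end{enumerate}
\end{Theorem}

P. Shalen \cite{Sh} conjectured that the rank of a hyperbolic manifold drops by at most one in a finite covering. We obtain this for coverings of rank $2$ of closed manifolds of large volume, in a stronger form.

\begin{Corollary}\label{twofree} Let $M$ be a closed orientable hyperbolic 3-manifold with $\vol(M)>v_0$. If $g(M)\ge4$, then every 2-generated subgroup of $\pi_1(M)$ is free.
\end{Corollary}

Like Agol, we start from a geometric limit based near the generators. In the presence of short geodesics the generators need not converge, and we use the limit only to find many closed geodesics that are far apart. After drilling these out, the two generators generate a free group. We put the geodesics back one at a time. The shrinkwrapping method of Calegari--Gabai \cite{CG} and Soma \cite{So} then gives an immersed handlebody that covers some of them and misses others. Gabai's theorem on the singular Thurston norm \cite{Ga} and the least area methods of \cite{FHS} turn it into an embedded one, and this leads to Theorem~\ref{structure}. In the second case of that theorem the handlebody can be pushed through the $I$-bundle, and it may then cross the manifold several times. We follow it until it stops or closes up to a proper covering space.

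\medskip All 3-manifolds are orientable, and $\F$ is the free group of rank $2$. A connected subset of $M$ is {\em non-elementary} if its fundamental group has non-abelian image in $\pi_1(M)$. A torus in $M$ bounds a solid torus or a knot exterior contained in a ball, so it has an elementary side. A closed curve in a handlebody of genus two is {\em separable} if it represents a power, possibly trivial, of a primitive element. A non-separable curve meets every essential disk, and an essential null-homologous curve is non-separable.

If $F\subset\partial X$ is incompressible, a {\em page} of $(X,F)$ is an essential $I$-bundle over a surface of negative Euler characteristic with horizontal boundary in $F$. By the theory of the characteristic submanifold \cite{JS}, a non-abelian group that stabilizes two lifts of $F$ to the universal covering of $X$ is carried by a page. In the group of a hyperbolic manifold of finite volume, a non-abelian 2-generated subgroup of infinite index is free \cite[Theorem VI.4.1]{JS}. We also make free use of the tameness theorem \cite{Ag1}, \cite{CG}, of the Poincar\'e conjecture, and of Waldhausen's results on homotopic incompressible surfaces \cite{Wa}.

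\section{Some geometric tools}

Both theorems are proved by contradiction. We fix a sequence of closed hyperbolic manifolds $M_n$ with $\vol(M_n)\to\infty$ and $g(M_n)>2$, and homomorphisms $\rho_n:\F\to\pi_1(M_n)$ whose images have finite index. We will show that along a subsequence the second conclusion of Theorem~\ref{structure} holds and $\rho_n$ is not onto. The index $n$ is usually omitted.

Let $\mu$ be a Margulis constant. Let $\epsilon$ be a much smaller universal constant, which is specified in the proof of Proposition~\ref{regions}.

\subsection{Geodesics that are far apart}

\begin{Lemma}\label{base} There are a universal constant $C_0$ and a point $p\in M$ with the following property. Let $\Omega$ be the union of $B(p,C_0)$ with the components of the $\epsilon$-thin part that meet it. Then $\rho$ factors through $\pi_1(\Omega,p)$ in such a way that two elements $u,v\in\F$ with non-commuting images are represented by loops of length at most $C_0$.
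\end{Lemma}

\pf We identify elements of $\F$ with their images. For $g\neq1$ let $X(g)$ be the set of points of $\mathbb H^3$ that are moved a distance at most $K$ by some non-trivial power of $g$. It is empty or a tube about the axis of $g$. By repeated use of \cite[Theorem 2.4]{KW} there are a universal $K$ and a basis $a,b$ of $\F$ such that some $x\in X(a)$ lies within distance $K$ of $X(b)$ or of $bX(a)$. So $x$ is moved at most $3K$ by a non-trivial power $u$ of $a$ and by a non-trivial power $v$ of $b$ or of $bab^{-1}$. These do not commute, since $\rho(\F)$ is not abelian.

Displacement decreases exponentially as one approaches the axis. Hence each point of $X(g)$ is at bounded distance from the $\epsilon$-thin tube about the axis. If there is no such tube, it is at bounded distance from the axis, whose image has length at most $K$. Join $x$ by shortest segments to these two tubes or axes and let $p$ be the image of $x$. This gives the factorization.\epf

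Because of $u$ and $v$ the injectivity radius at $p$ is bounded below. We pass to a subsequence for which $(M_n,p)$ converges geometrically to $(M_\infty,p)$. The limits of $u$ and $v$ generate a non-elementary group.

\begin{Lemma}\label{infinite} The manifold $M_\infty$ is not geometrically finite.
\end{Lemma}

\pf It has infinite volume, for otherwise the volumes of the $M_n$ would be bounded \cite{Th}. Suppose that it is geometrically finite. Let $K\subset\mathbb H^3$ be the convex hull of the preimages of $B(p,C_0+1)$ and of the $\epsilon$-thin part. Its quotient is the union of a compact set and the $\epsilon$-cusps.

Put a cusp of rank one at $\infty$ in the upper half space. All the sets whose hull we take, except the horoball at $\infty$, lie in a vertical slab. Far from this slab $K$ therefore coincides with the horoball. So the boundary of the 1-neighborhood of $K$ projects to a non-empty strictly convex surface that is horospherical outside a compact set.

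Smooth this surface and transfer a large compact part of it to $M_n$. Continue it along the boundaries of the 1-neighborhoods of the $\epsilon$-tubes, which converge to the horospheres. For large $n$ we get a compact submanifold of $M_n$ that contains $\Omega$ and has non-empty locally convex boundary. Its group has infinite index in $\pi_1(M_n)$, contrary to Lemma~\ref{base}.\epf

Some element of the commutator subgroup of $\langle u,v\rangle$ is loxodromic in the limit. Let $\beta\subset M$ be its closed geodesic. We add to $\Omega$ a ball about $p$, of radius independent of $n$, so that this element is homotopic to $\beta$ within $\Omega$.

\begin{Proposition}\label{regions} For every $R$ there is $\epsilon'>0$ such that the following holds for every $k$ and all large $n$. There are closed geodesics $\gamma_1,\dots,\gamma_k$ in $M$, graphs $A_i$ consisting of $\gamma_i$ and a geodesic arc with ends on $\gamma_i$, and compact connected submanifolds $O_i$, with these properties:
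\begin{enumerate}
\item $A_i$ is non-elementary and disjoint from $\Omega$.
\item $O_i$ contains the $R$-neighborhood of $A_i$ and of each $\epsilon$-thin component within distance $1$ of $\gamma_i$. The curve $\gamma_i$ is rationally null-homologous in $O_i$.
\item Let $O_i^+$ be the union of the 1-neighborhood of $O_i$ with the $\epsilon'$-thin components that meet it. The sets $O_i^+$ are at distance more than $R$ from each other and from $\beta$.
\end{enumerate}
\end{Proposition}

\pf By Lemma~\ref{infinite} and a theorem of Bonahon (\cite{Bo}, \cite[Theorem 1.3]{KL}), $M_\infty$ contains a sequence of closed geodesics leaving every compact set. Join $p$ to them by minimizing segments and lift these to segments with a common initial point. We may assume that their directions converge. Two late segments then stay close for a long time, so the convex hull of the two lifted geodesics at their ends projects far from $p$. High powers of the two corresponding translations generate a Schottky group. Its convex core projects to within a universal distance of the image of this hull.

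Suppose that the projected core enters a $\mu$-cusp. The convex hull of the limit set then meets two different $\mu$-horoballs. So it contains a segment that joins two such horoballs and otherwise avoids all of them. Replace this segment by their common perpendicular. Choose parabolics $\pi_1,\pi_2$ that preserve the two horoballs and move the feet of the perpendicular by a large but universally bounded distance. In words in $\pi_1\pi_2$ and $\pi_1^2\pi_2^2$ the $\pi_j$ occur only with exponents $\pm1,\pm2$. Hence these two elements generate a Schottky group whose convex core projects to within a universal distance of the segment.

In either case we find Schottky subgroups of rank two whose projected convex cores leave every compact set and enter the $\mu$-cusps only to a universal depth. We fix $\epsilon$ so small that their 2-neighborhoods miss the $\epsilon$-cusps. In such a core let $\gamma_i$ be the geodesic of the commutator of the generators. For the arc take the image of a shortest segment between two lifts of it. Let $O_i$ be a compact submanifold slightly larger than the $R$-neighborhood of the union of the projected core with the $\epsilon$-tubes within distance $2$ of it. Fix $\epsilon'$ so that the 2-neighborhood of $O_i$ misses the $\epsilon'$-cusps. The sets $O_i^+$ are compact and leave every compact set. Choose $k$ of them far apart and transfer them to $M_n$.\epf

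We fix $R$ much larger than the universal constants in the proof of Lemma~\ref{surface} below. A number or a set of indices is called {\em large} if it, or its cardinality, tends to infinity with $k$.

By an arbitrarily small change of the metric we make the $\gamma_i$ simple, keeping the curvature constant near them (cf. \cite[Lemma 5.5]{Ca}), and we straighten the arcs again. For $J\subset\{1,\dots,k\}$ put $\gamma_J=\bigcup_{i\in J}\gamma_i$ and $M_J=M-\gamma_J$. As the complement of a geodesic link, $M_J$ admits a hyperbolic structure of finite volume.

\subsection{Surfaces in the drilled manifolds}

We give $M_J$ a different, incomplete metric. In a thin tube about $\gamma_i$ the metric of $M$ is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dl^2$. For $\eta$ much smaller than the radius of the tube we replace it by
$$dr^2+f(r)^2d\theta^2+g(r)^2dl^2,\qquad r>-\eta .$$
Here $g(r)=\cosh(r+\eta)$ on the inner half of the tube, and $g$ is interpolated to $\cosh r$ on the outer half. The function $f$ is a convex smoothing of $\max(0,\sinh r)$ on $[-\eta,\eta]$ that satisfies $f''\ge f$ and vanishes to second order at $-\eta$. The curvatures $-f''/f$, $-g''/g$ and $-f'g'/fg$ are at most $-2/3$. The natural map to $M$ is 2-Lipschitz.

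A {\em $J$-cover} $\hat M$ is a covering space of $M_J$ with this metric, in which finitely many toral ends to which the meridian lifts may have been filled in again with the metric of $M$. The unfilled components of the preimage of the modified tubes are the {\em horns} of $\hat M$.

The completion of the universal covering of $\hat M$ adds one line to each lifted horn. It is a CAT$(-2/3)$ space by the warped product theorem of \cite{AB} and the Cartan--Hadamard theorem. As for the Weil--Petersson metric, a complete geodesic that meets an added line coincides with it. Indeed, otherwise a detour at distance $t$ from the line would save a length of order $t$ and cost only $O(t^2)$. Closed geodesics in a $J$-cover will be made simple and disjoint by further small perturbations without comment.

\begin{Lemma}\label{surface} There is a universal constant $c$ with the following property. Let $\hat M$ be a $J$-cover and $L\subset\hat M$ a geodesic link containing the cores of the filled ends. Let $\Sigma\subset\hat M-L$ be a closed incompressible surface of genus two with non-trivial image in $\pi_1(M)$. Assume one of the following:
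\begin{enumerate}
\item[(i)] $\Sigma$ is $\pi_1$-injective in $M_{J-\{i\}}$ for every $i$.
\item[(ii)] No end is filled, $\pi_1(\hat M)$ injects into $\pi_1(M_{J-\{i\}})$ for every $i$, and $L$ contains a lift of $\beta$ in whose complement $\Sigma$ is incompressible.
\end{enumerate}
Then $\Sigma$ is homotopic in $\hat M-L$ to a map $\phi$ such that:
\begin{enumerate}
\item $\phi(\Sigma)$ meets the preimages of at most $c$ of the sets $O_i$. Moreover $\Sigma$ is isotopic in $\hat M-L$ to a surface with the same property.
\item If $\phi(\Sigma)$ meets a horn over $\gamma_i$, there is an essential subsurface $Z\subset\Sigma$ with $\chi(Z)<0$ that is mapped into the component of the preimage of $O_i$ containing this horn. The image of some loop in $Z$ is homotopic within $O_i$ to a closed geodesic.
\end{enumerate}
We call $Z$ a {\em trace} with index $i$. Two traces that are pairs of pants and have different indices are not homotopic in $M$, even if they come from different applications of the lemma.
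\end{Lemma}

\pf The completion of the universal covering of $\hat M-L$ is CAT$(-1/2)$. This is a local statement, proved near $L$ in \cite{Al}; see also \cite{So}. Take a one-vertex triangulation of $\Sigma$ with an edge that is essential in $M$. Map this edge to its closed geodesic and straighten the other edges and the triangles. The comparison triangles give $\Sigma$ a metric of curvature $-1/2$ with one cone point of angle at least $2\pi$. By Ahlfors' lemma the resulting map to $M$ is 3-Lipschitz for the conformal hyperbolic metric on $\Sigma$. We obtain $\phi$ by an arbitrarily small push off the singular set.

Consider an essential loop in $\Sigma$ of universally bounded length whose image meets $O_i^+$. We claim that it is essential in $M$. Otherwise it bounds a disk of bounded diameter, so it is trivial in $M_{J-\{i\}}$. This contradicts (i). Under (ii) the loop is trivial in $\hat M$. It then bounds a disk of bounded diameter in $\hat M$, which misses the lift of $\beta$. This is again a contradiction.

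Each component of the $\epsilon/6$-thick part of $\Sigma$ has bounded diameter and a non-abelian group generated by loops of bounded length. If its image meets $O_i^+$, then by the claim this group has non-abelian image in $\pi_1(M)$. In particular the image of $\Sigma$ does not lie in a thin component inside $O_i^+$. So if it meets $O_i$, some point of $\Sigma$ maps to an $\epsilon'$-thick point of $O_i^+$. By the claim the injectivity radius of $\Sigma$ is bounded below at that point. Since $\Sigma$ has area $4\pi$, this happens for a bounded number of indices.

A $\pi_1$-injective map of a closed surface that is homotopic to an embedding is homotopic to an embedding in any neighborhood of its image (\cite{FHS}, \cite[Theorem 2.5]{CM}). This proves 1.

Let $y\in\Sigma$ map into a horn over $\gamma_i$. If $y$ is in the thick part, let $Z$ be its component. Otherwise, by the claim, the whole thin annulus containing $y$ maps into an $\epsilon$-thin component within distance $1$ of $\gamma_i$, and we let $Z$ be an adjacent thick component. In both cases $Z$ maps deep into $O_i$. Up to conjugation, the non-commuting pairs that move a given point a bounded distance and generate a discrete torsion-free group form a compact set. So some word of bounded length in the generators of $\pi_1(Z)$ has its axis at bounded distance from the image of $Z$. This proves 2.

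Finally, if $Z$ is a pair of pants, its standard generators have bounded length. The points moved a bounded distance by two non-commuting elements of $\pi_1(M)$ form a set of bounded diameter, by the Margulis lemma. Hence the homotopy class of $Z\to M$ determines $i$.\epf

\begin{Proposition}\label{trace} In the situation of Lemma~\ref{surface}, suppose that $\Sigma$ bounds a handlebody $N\supset L$ with $\hat M-N\cong\Sigma\times\mathbb R$. If the image of $\pi_1(N)$ has finite index in $\pi_1(M)$, then $\Sigma$ has a trace at some horn.
\end{Proposition}

\pf The group $\pi_1(N)$ acts on the completed universal covering of $\hat M$. This action is non-elementary, because there is an equivariant Lipschitz map to the universal covering of $M$. The kernel of $\pi_1(N)\to\pi_1(M)$ is a non-trivial normal subgroup. If it had bounded orbits, its fixed point set would be a non-empty invariant convex subset of one added line, which is impossible. So the kernel contains an element with an axis. This axis is not an added line, since a translation along such a line is essential in $M$. It therefore projects to a closed geodesic $\delta\subset\hat M$.

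As $\delta$ is null-homotopic in $M$, its image is not a geodesic of $M$. So $\delta$ meets a horn. Expand $N$ along the product until it contains $\delta$, and apply Lemma~\ref{surface} to $L\cup\delta$. A ray in the horn from $\delta$ to infinity has intersection number $\pm1$ with $\Sigma$. Hence it meets $\phi(\Sigma)$.\epf

We will always use Proposition~\ref{trace} repeatedly. We start with $J=I$ for some large set $I$, and each time a trace is found we remove its index from $J$. This gives traces with distinct indices $i_1,\dots,i_m$.

\section{Some topological lemmas}

\begin{Lemma}\label{outside} If $U\subset M$ is a non-elementary handlebody of genus two, then $\partial U$ is incompressible in the complement of $U$.
\end{Lemma}

\pf Otherwise $U$ together with a 2-handle is a manifold of genus at most $2$ bounded by tori. Each complementary piece is a solid torus or a knot exterior in a ball. The latter can be replaced by a solid torus without changing the homeomorphism type of $M$. Thus $g(M)\le2$, contrary to our assumption.\epf

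\begin{Lemma}\label{seifert} \begin{enumerate}
\item A connected Seifert submanifold $Q\subset M$ whose fibre is essential in $M$ lies in a solid torus bounded by a component of $\partial Q$.
\item Let $X\subset M$ be a non-elementary handlebody of genus two. Let $T$ be a solid torus that meets $X$ in an annulus whose core $a$ winds at least twice around $T$. Then $a$ is primitive or non-separable in $X$.
\end{enumerate}
\end{Lemma}

\pf No component of $\partial Q$ lies in a ball, so each bounds a solid torus. One of these contains $Q$, since $M$ is not a Dehn filling of $Q$.

If $a$ were trivial in $X$, then $M$ would contain a punctured lens space. Suppose that $a$ is a proper power of a primitive element. Primitive elements of $\pi_1(X)$ are essential in $M$. An essential disk missing $a$ cuts from $X$ a solid torus containing $a$. Its union with $T$ is Seifert fibered over a disk with two cone points, contrary to the first part.\epf

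A handlebody $U\subset M$ of genus two {\em holds} the set $I$ if each $\gamma_i$ with $i\in I$ lies in $U$ and is null-homologous there. A submanifold $C$ {\em carries} the index $i$ relative to $J\ni i$ if $\gamma_i\subset C$ and, for a base point next to $\gamma_i$, the image of $\pi_1(O_i-\gamma_i)$ in $\pi_1(M_J)$ lies in that of $\pi_1(C-\gamma_J)$.

\begin{Lemma}\label{hold} Let $U$ hold $I$, where $|I|\ge4$. Then $\partial U$ is incompressible in $M_I$, and $(U-\gamma_I,\partial U)$ has no page. If $J\supset I$ and $\gamma_J$ misses $\partial U$, then after an isotopy in $M_J$ the handlebody $U$ contains all but $c$ of the $O_i$ with $i\in I$.
\end{Lemma}

\pf Each $\gamma_i$ with $i\in I$ is non-separable in $U$. With Lemma~\ref{outside} this shows that $\partial U$ is incompressible as soon as one of them is removed. The complement in $U$ of a page has at most three components, all bounded by tori. Each of them is elementary, so it contains at most one $\gamma_i$. For the last assertion apply Lemma~\ref{surface} to $\partial U\subset M_J$.\epf

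From now on $A_i$ denotes a regular neighborhood of the graph, and $Y_I$ is the closure of $M-\bigcup_{i\in I}A_i$. For a surface, $\chi_-$ is the sum of $-\chi$ over the components that are not spheres.

\begin{Lemma}\label{norm} For $I\ne\emptyset$ the manifold $Y_I$ is irreducible and atoroidal, and its finitely generated subgroups are separable. A singular closed surface $S$ in $Y_I$ that is homologous to $\sum w_i[\partial A_i]$ satisfies
$$\chi_-(S)\ge 2(\max w_i-\min w_i).$$
\end{Lemma}

\pf A ball or a solid torus in $M$ contains no $A_i$. So $Y_I$ is irreducible, and an incompressible torus would lie in a ball and lift to the universal covering of $M$. There the preimage of the graphs consists of geodesic lines and geodesic segments ending on them. The distance from a generic point has no local maximum on this set. By exhausting with balls about that point one sees that its complement has free fundamental group. So there is no such torus. Thus $Y_I$ is hyperbolizable, and separability is the theorem of Agol and Wise \cite{Ag2}, \cite{Wi}.

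By \cite[Corollary 6.18]{Ga} it suffices to prove the inequality for embedded $S$. Then $S$ bounds an integer-valued function on $M-S$ that equals $w_i$ on $A_i$. For each integer $t$ with $\min w_i<t\le\max w_i$, the boundary of the set where this function is at least $t$ is a union of components of $S$. It is not null-homologous in $Y_I$, so it contains a component of genus at least two.\epf

The next proposition is the step from immersed to embedded handlebodies.

\begin{Proposition}\label{embed} Let $f:N\to M$ be an immersion of a handlebody of genus two. Suppose that $f(\partial N)$ misses $O_i$ for $i\in I$, so that $f$ covers $O_i$ with some degree $w_i\ge0$. Suppose that at least two of the $w_i$ vanish and at least two do not. Then all $w_i\le1$. There is a handlebody $V\subset M$ of genus two that holds $\{i\mid w_i=1\}$ and such that the image of $\pi_1(V)$ contains a conjugate of $f_*\pi_1(N)$.
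\end{Proposition}

\pf Put $Y=Y_I$, $N^\circ=f^{-1}(Y)$ and $S=\partial N$. Lemma~\ref{norm} gives $w_i\le1$.

\smallskip\noindent (a) {\em We may assume that $N^\circ$ is a compact core of a covering space of $Y$.} Take the covering corresponding to $f_*\pi_1(N^\circ)$. Choose a compact core that meets its boundary exactly in the lifts of the surfaces $\partial A_i$ that lie in $N^\circ$, and glue the $A_i$ back in. The group of the resulting manifold is a quotient of $\pi_1(N)$. Its boundary is homologous to $S$ in $Y$, so it has a component of genus at least two. Since the first Betti number is at most two, the boundary is connected of genus two. A 2-generated group with a presentation of deficiency two is free, so this manifold is a handlebody. We replace $N$ by it.

By Lemma~\ref{norm} the surface $S$ is incompressible in the covering. By \cite{FHS} we may take it to be of least area for a metric on $Y$ with convex boundary.

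\smallskip\noindent (b) {\em The sheets overlap along annuli.} By separability there is a finite regular covering $\tilde Y\to Y$, of degree $d$ say, in which all elevations $N_1,\dots,N_r$ of $N^\circ$ are embedded. Their frontiers have least area. After the usual perturbation they meet in essential curves and bound no product regions \cite{FHS}.

Since $w_i\le1$, no component of $\partial\tilde Y$ lies in two elevations. Replace two elevations $N_s,N_t$ by their union. The frontiers of the new family still project to a singular surface homologous to $d[S]$. By Lemma~\ref{norm} its Euler characteristic is at most $-2d$, which is the value for the old family. The difference is the Euler characteristic of the frontier of $N_s\cap N_t$, and none of the pieces of this frontier is a disk. So all of them are annuli.

\smallskip\noindent (c) {\em There is an embedded subhandlebody.} We first check that an essential annulus $E\subset N^\circ$ with boundary in $S$ is incompressible in $N$. Otherwise $E$ splits $\pi_1(N)$ over the trivial group. A side containing a lift of some $A_i$ has non-abelian image, which must be all of $\pi_1(N)$. So $E$ separates, and the other side is bounded by a torus and contains no such lift. That side is a solid torus, as $Y$ is atoroidal. Since $N$ contains no punctured lens space, $E$ is longitudinal on it. So $E$ is boundary parallel, a contradiction.

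Essential annuli of $(N^\circ,S)$ therefore cut $N$ into solid tori and one handlebody of genus two, which contains all lifts of the $A_i$. In particular $(N^\circ,S)$ has no page. Cutting along the frontier of its characteristic submanifold we write
$$N=H\cup Q_1\cup\dots\cup Q_l,$$
where $H$ is a handlebody of genus two and the $Q_j$ are disjoint solid tori attached along essential annuli. We may assume that no two of these annuli are parallel in $\partial H$.

By (b) and the enclosing property of the characteristic submanifold, each elevation of $\partial H$ in $N_s$ can be isotoped off the frontier of every $N_t$. Take $\partial H$ of least area. By \cite{FHS} its elevations are then disjoint from all these frontiers. So the part of $N_s$ over $H$ misses $N_t$ for $t\neq s$. Hence $f$ embeds $H$ and maps the $Q_j$ into its complement.

\smallskip\noindent (d) {\em We embed the solid tori.} The pair $(\overline{Y-H},\partial H)$ has no page. Otherwise the rest of $\overline{M-H}$ would be bounded by tori, so it would be elementary; but it contains the $A_i$ with $w_i=0$. By the enclosing theorem \cite{JS}, the maps $f|Q_j$ are therefore homotopic, relative to the attaching annuli, into disjoint solid tori $T_j$ in the complement of $H$. Let $V'$ be the union of $H$ and the $T_j$, attached along these annuli only. The image of $\pi_1(V')$ contains $f_*\pi_1(N)$.

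An outermost piece of a meridian disk of $N$ is an essential disk of $H$ that meets the annuli in at most one arc. So some essential disk of $H$ misses them. Cutting along it shows that $V'$ is obtained by adding a 1-handle to one or two pieces, each a union of solid tori along annuli. The cores of these annuli are non-trivial powers of primitive elements of $\pi_1(N)$, so they are essential in $M$. By Lemma~\ref{seifert} each piece lies in a solid torus bounded by one of its boundary tori. The 1-handle lies outside these solid tori, since $V'$ is non-elementary. Their union with the 1-handle is the required $V$. The curves $\gamma_i$ with $w_i=1$ are null-homologous in $V$ because they were so in $N$.\epf

We also need a version of this argument for collars.

\begin{Proposition}\label{collar} Let $U$ hold $I$ and contain the $O_i$ with $i\in I$. Let $Z\subset\partial U$ be a connected surface, the complement of one or two essential annuli, that is $\pi_1$-injective in $U$. Assume that $\pi_1(Z)=G\cap\pi_1(\partial U)$ for a subgroup $G$ of $\pi_1(\overline{M-U})$ isomorphic to the closed orientable surface group of genus two.

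Let $i_1,\dots,i_m\in I$ be distinct, with $m$ and $|I|-m$ large. Suppose that for each $s$ some loop in $Z$ is homotopic in $U-\gamma_{I-\{i_1,\dots,i_s\}}$ to a closed geodesic in $O_{i_s}$. Then, after an isotopy of $U$, there are a collar $C=Z\times[0,2]$ of $Z=Z\times0$ in $U$ and large sets $I_1,I_2$ such that $Z\times[j-1,j]$ carries the indices in $I_j$, relative to $I_1\cup I_2$.
\end{Proposition}

\pf Let $J$ be obtained from $I$ by removing the first half of the $i_s$. Let $\hat M\cong\Sigma\times\mathbb R$ be the covering of $M_J$ corresponding to $G$. It contains a lift $\hat U$ of $U-\gamma_J$ with group $\pi_1(Z)$. This lift lies above some level surface, since $G$ is carried by the complement of $U$. One component $\hat Z$ of $\partial\hat U$ faces that level surface, and its inclusion in $\hat U$ is a homotopy equivalence. The geodesics in the $O_i$ with $i\in I-J$ lift to a link $L\subset\hat U$.

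By Lemma~\ref{surface} there is a surface $\Sigma'$ above $L$, isotopic to a level, that misses the preimages of all but $c$ of the $O_i$. We discard the exceptional indices. The part of $\hat U$ below $\Sigma'$ is compact. It contains a component of the preimage of $O_i$ for each $i\in I-J$.

The part of $\hat M$ beyond a component of $\partial\hat U$ other than $\hat Z$ has the same group as that component. After removing inessential curves of intersection, the pieces of $\Sigma'$ in such a part are parallel to its boundary, and we push them just inside $\hat U$. Now the components of $\Sigma'\cap\hat U$ are parallel to $\hat Z$. From the outermost regions of parallelism and a thin collar in $\hat Z$ we obtain a product $C_1\cong Z\times[0,1]$, immersed in $U$, with bottom $Z$. Its frontier misses the $O_i$. It covers $O_i$ with degree $w_i$, where $w_i>0$ for $i\in I-J$ and $w_i=0$ for $i\in J$.

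The frontier of $C_1$ and the annuli $\partial U-Z$ form a singular closed surface of genus two, homologous in $Y_I$ to $\pm\sum w_i[\partial A_i]$. So $w_i\le1$, and we can repeat steps (a) and (b) of the previous proof in $U\cap Y_I$, with surfaces of least area relative to $\partial Z$. In step (a) the filled core is again a product over $Z$, because its group is a quotient of $\pi_1(Z)$ and $\pi_1(Z)$ injects into $\pi_1(U)$.

An incompressible annulus in $C_1$ with boundary in the frontier is parallel to the frontier across a solid torus, which contains no $A_i$. By the annulus theorem, any annulus found in step (b) would thus give a product region. So the elevations are disjoint and $C_1$ is embedded. By construction its group, after the $A_i$ are removed, contains $\pi_1(O_i-A_i)$ for $i\in I-J$. Hence $C_1$ carries these indices.

The handlebody $\overline{U-C_1}$ is isotopic to $U$ in $M_J$. By Lemma~\ref{hold} we move everything by an isotopy in $M_I$ so that it contains all but $c$ of the $O_i$ with $i\in J$. The same argument for the second half of the $i_s$ now gives the second layer.\epf

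Let $P\subset M$ be a twisted $I$-bundle over a once-punctured Klein bottle or a twice-punctured projective plane, with horizontal boundary $F$. We call $P$ {\em good} if there are a set $I$ and a number $m$, with $m$ and $|I|-m$ large, such that:
\begin{enumerate}
\item $P$ holds $I$ and contains the $O_i$ with $i\in I$.
\item Let $i\in J\subset I$ with $|I-J|\le m$. Consider an essential subsurface of $\partial P$ with $\chi<0$ whose group is conjugate in $\pi_1(P-\gamma_J)$ into that of $O_i-\gamma_i$. Then it is isotopic into $F$, or it is isotopic to one fixed pair of pants.
\end{enumerate}

\begin{Lemma}\label{good} In Proposition~\ref{collar} suppose that $Z$ is the horizontal boundary of such an $I$-bundle $P_0$ in the complement of $U$. Then $P=P_0\cup C$ is good after an isotopy.
\end{Lemma}

\pf Put $I=I_1\cup I_2$ and choose $m$ large, but small compared with $|I_1|$ and $|I_2|$. The first condition is obtained at the end from Lemma~\ref{hold}. For the second we use the following remark. If $\Phi\subset P-\gamma_J$ is incompressible and $\partial$-incompressible with boundary in $\partial P$, then the tree dual to $\partial\Phi$ in $\partial P$ embeds in the tree dual to $\Phi$. So a subgroup of $\pi_1(\partial P)$ that is conjugate into one side of $\Phi$ is conjugate into a component of $\partial P-\partial\Phi$.

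\smallskip\noindent{\bf 1. case:} For all $J$ with $|I-J|\le m+c$, no essential vertical rectangle of $C$ can be isotoped off $\gamma_J$. Then $Z\times0$ is $\partial$-incompressible in $P-\gamma_J$, and the remark puts the subsurface into $F$.

\smallskip\noindent{\bf 2. case:} For some such $J$ a rectangle misses $\gamma_J$. We replace $I$ by $J$. Cutting $C$ along the rectangle leaves $Z_0\times[0,2]$ with $\chi(Z_0)=-1$, and possibly a solid torus. The solid torus contains no $\gamma_i$, as these curves are null-homologous in $C$. So each of the two layers of $Z_0\times[0,2]$ holds a large set. By Lemma~\ref{hold} it carries this set once $c$ indices are discarded. We regard the vertical boundary of the layers as part of $\partial P$.

The boundary of each layer is incompressible after its geodesics are removed. Hence $Z_0\times1$ is $\partial$-incompressible. By the remark, the subsurface lies in $Z_0\times2\subset F$ or in $Z_0'=\partial P-(Z_0\times[0,2])$. In the second case it is homotopic into $Z_0\times0$ within $P'=\overline{P-Z_0\times[0,2]}$. So it lies in a page of $P'$ joining $Z_0'$ to $Z_0\times0$.

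There is at most one such page, and its base is a pair of pants or a punctured torus. If it is a punctured torus, then $P'\cong P$ is a product over $Z_0'$, and $P$ is the bundle over the Klein bottle. The core of the vertical annulus of $P$ is non-separating in $Z_0'$, hence primitive. This is false, as it represents $x^2y^2$ in a suitable basis.\epf

\section{The proof of Theorems~\ref{main} and \ref{structure}}

\subsection{The handlebody and its complement}\label{first}

By Lemma~\ref{base}, $\rho$ lifts through $\pi_1(\Omega)$ to every $\pi_1(M_J)$. For $|J|\ge3$ the image has infinite index, because the first Betti number of $M_J$ is at least $3$. So the lift is injective. The corresponding covering $\hat M_J$ is an open handlebody of genus two, and $\beta$ lifts to a non-separable curve in it. For $|J|\ge4$ condition (ii) of Lemma~\ref{surface} holds.

Starting with all $k$ indices, we apply Proposition~\ref{trace} about $k/2$ times. Let $J$ be the set of remaining indices. For each $i\notin J$ the trace with index $i$ gives a closed geodesic in $\hat M_J$ that lies over $O_i$. Apply Lemma~\ref{surface} to the union of these geodesics and the lift of $\beta$. We obtain a handlebody $N\subset\hat M_J$ that contains them and whose boundary misses the preimages of all but $c$ of the $O_i$. Among the other indices, $N$ covers $O_i$ with positive degree if $i\notin J$ and with degree zero if $i\in J$.

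Proposition~\ref{embed} and Lemma~\ref{hold} now give a handlebody $V\subset M$ of genus two that holds a large set $I$ and contains the corresponding $O_i$. The image of $\pi_1(V)$ contains a conjugate of $\rho(\F)$. Put $W=\overline{M-V}$. It has incompressible boundary and lies in $M_I$, so it is irreducible and atoroidal.

For large $J\subset I$ take the covering of $M_J$ corresponding to $\pi_1(V-\gamma_J)$ and fill the ends that lie in $V$. Condition (i) holds for $\partial V$, so Proposition~\ref{trace} gives a large number of traces on $\partial V$. Consider the Bass--Serre tree of $M_J$ split along $\partial V$. The group of a trace fixes the edge $e$ of $\partial V$. It also fixes the vertex of the lift of $V$ that contains the horn, and this is not an end of $e$. Since $V-\gamma_J$ has no page, this vertex is adjacent to the $W$-vertex of $e$. So the trace lies in a page $P_0$ of $W$.

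As $\chi(W)=-1$, the base of $P_0$ has Euler characteristic $-1$ and the rest of $W$ consists of solid tori. This proves Theorem~\ref{structure}.

\medskip From now on we assume that $\rho$ is onto. We enlarge $P_0$ as far as possible. A solid torus that is attached along a single annulus is then wound around at least three times by it.

The base of $P_0$ is not a pair of pants, since all traces would otherwise be homotopic pairs of pants. Furthermore
$$H^2(W)\cong H_1(W,\partial W)\cong H_1(M,V)=0 .$$
This excludes a closed base and a punctured torus. It also excludes a twice-punctured projective plane with both vertical annuli on the same solid torus. So the base is a once-punctured Klein bottle with one solid torus, or a twice-punctured projective plane with two.

Let $Z$ be the horizontal boundary of $P_0$. The two lifts of $\partial W$ on either side of a lift of $P_0$ have stabilizers that intersect in $\pi_1(Z)$. The traces, pushed across $P_0$, provide the loops required in Proposition~\ref{collar} for $U=V$. By Lemma~\ref{good} we can therefore move a collar of $Z$ from $V$ to $P_0$ so that the $I$-bundle becomes good.

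We have reached a decomposition of the following kind:
$$M=X\cup P\cup T_1\qquad\hbox{or}\qquad M=X\cup P\cup T_1\cup T_2 .\eqno(*)$$
Here $X$ is a non-elementary handlebody of genus two, and $P$ is a good twisted $I$-bundle with horizontal boundary $F=X\cap P$. The boundary of the solid torus $T_j$ consists of one annulus in $\partial X$ and one vertical annulus of $P$. Their core $a_j$ winds $d_j\ge3$ times around $T_j$.

\subsection{Immersed handlebodies}

We consider an arbitrary decomposition $(*)$ and write $X^+$ for the union of $X$ and the $T_j$. Declare each $T_j$ to be {\em open} or {\em closed}, with at least one open. Let $F^+\subset\partial X$ be the union of $F$ with the annuli $X\cap T_j$ of the closed tori.

For each open $T_j$ choose $k_j\ge1$. Join the two boundary curves of $F^+$ on $\partial T_j$ by an annulus that starts in the direction away from $X\cap T_j$ and wraps around $\partial T_j$, covering $\partial T_j-X$ exactly $k_j$ times. The result is an immersed closed surface $S$ of genus two in $X^+$. If all tori are open and all $k_j=1$, then $S=\partial X^+$. The next lemma involves only $X^+$.

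\begin{Lemma}\label{inject} Suppose that $k_j<d_j$ for the open tori, and that every essential disk of $X$ meets the union of their curves $a_j$ at least twice. Then $S$ is $\pi_1$-injective in $X^+$, and it lifts to an embedding in the covering corresponding to $\pi_1(S)$.
\end{Lemma}

\pf By the loop theorem $F^+$ is $\pi_1$-injective in $X$, and no lift of $F^+$ to the universal covering of $X$ is adjacent to both sides of one lifted annulus. In the $d_j$-fold covering of $T_j$ the wrapping annulus embeds and joins two different lifts of $X\cap T_j$. So the tree dual to $\partial F^+$ in $S$ maps locally injectively to the Bass--Serre tree of $X^+$, and the vertex groups inject. This proves injectivity. The covering consists of the covering of $X$ corresponding to $F^+$, these coverings of the open tori, and trees of further pieces. The surface $S$ embeds in the union of the first two kinds.\epf

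Let $N$ be a handlebody of genus two that is glued from finite coverings of $X$, $P$ and the $T_j$, and so immersed in $M$. We say that $N$ {\em faces} $X$ if $\partial N$ is a surface $S$ as above and $N$ lies on the side of $F^+$ away from $X$. Facing $P$ is defined in the same way, with the roles of $X$ and $P$ exchanged. The following two moves add a collar to $N$, so they do not change the image of $\pi_1(N)$.

\medskip\noindent{\em Closing.} If $k_j=d_j$, attach the $d_j$-fold covering of $T_j$ along the wrapping annulus, which is longitudinal on it. The torus $T_j$ becomes closed.

\medskip\noindent{\em Reflecting.} Suppose that the piece faced by $N$ is a twisted $I$-bundle with horizontal boundary $F^+$. Attach its double covering $F^+\times[0,1]$ along $F^+\times0$. The new handlebody faces the other piece. For an open torus $k_j$ increases by one, and a closed torus becomes open with $k_j=1$.

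\begin{Proposition}\label{stop} Let $N$ face $X$, and let $\pi_1(N)\to\pi_1(M)$ be onto. Suppose that for each open torus $k_j<d_j$ and $a_j$ is non-separable in $X$. Then exactly one torus is open, and one of the following holds:
\begin{enumerate}
\item $X$ is a twisted $I$-bundle over a once-punctured Klein bottle, with horizontal boundary $F^+$.
\item $X=H\cup T$. Here $H$ is a twisted $I$-bundle over a twice-punctured projective plane, with horizontal boundary $E\subset F$. The solid torus $T$ is attached along a vertical annulus that winds at least three times around it. The surface $E\subset\partial P$ contains loops as required in Proposition~\ref{collar} for $U=P$.
\end{enumerate}
\end{Proposition}

\pf Let $I$ and $m$ be as in the definition of a good bundle, and let $J\subset I$ with $|I-J|\le m$. By Lemmas~\ref{hold} and \ref{inject}, $S$ satisfies condition (i) and embeds in its covering of $M_J$. Remove the preimage of $\gamma_J$ from $N$ and attach the half of that covering which lies on the other side of $S$. The result is a covering of $M_J$. Filling its ends in $N$ gives a $J$-cover to which Proposition~\ref{trace} applies. We obtain $m$ traces on $S$, at horns outside $N$.

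Work in the universal covering of $M_J$. The group of a trace stabilizes a lift $\tilde S$, which lies in a lift of $X^+$. It also stabilizes the lift $\tilde P$ of $P-\gamma_J$ that contains the horn. These lifts of $X^+$ and $P-\gamma_J$ are adjacent, since $P-\gamma_J$ has no page. Let $\Pi$ be the lift of $\partial P$ between them. As $\tilde P$ is not a piece of $N$, the surfaces $\tilde S$ and $\Pi$ share no lift of $F$.

We compute their common stabilizer in the Bass--Serre tree of $X^+$. At a lift of $X$ met by both surfaces, they lie in different lifts of $F^+$. So the common vertex group is cyclic, or $(X,F^+)$ has a page. In the second case the page is unique. If $E$ is its horizontal boundary, the vertex group is that of a component of the essential intersection $E\cap F$. Such a component determines the pair $(\tilde S,\Pi)$ up to a covering transformation, so it occurs only once in the quotient graph. Hence a non-abelian common stabilizer is the group of a surface that is made of components of $E\cap F$ and vertical annuli, and that embeds in both $S$ and $\partial P$.

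Thus the page exists and each trace is homotopic to a subsurface of $\partial P$. Since $P$ is good, this subsurface lies in $F$, and so in $E\cap F$, or it is the fixed pair of pants. A given pair of pants occurs for at most one index. So some component of $E\cap F$ with $\chi<0$ is not a pair of pants. Moreover $F^+$ does not contain two disjoint punctured tori. Therefore $E$ is connected, the page is twisted, and the rest of $X$ consists of solid tori.

If $E$ is a twice-punctured torus, then $E=F^+$. The attaching annulus of the solid torus is longitudinal because $X$ is a handlebody, and 1 holds.

Let $E$ be a four-punctured sphere. The two vertical annuli lie on different solid tori, since $H_2(X;\mathbb Z_2)=0$. Denote their cores by $c_1,c_2$ and their winding numbers by $r_1,r_2$. Since $X$ is a handlebody we may assume that $r_1=1$. Then $c_2$ is a power of a primitive element. The curves of the open tori are among $c_1,c_2$, so $c_1$ is the only one. If $r_2=1$, then $c_1$ is primitive, which is excluded. If $r_2=2$, then 1 holds. If $r_2\ge3$, then 2 holds: $E\subset F$ because $E\cap F$ is not a union of pairs of pants and annuli, and all but one of the traces lie in $E$.\epf

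\subsection{The end of the proof}

We return to the decomposition $(*)$ found in section~\ref{first}, in which $X$ is isotopic to $V$.

Suppose that some $a_j$ is primitive in $X$. Then $X\cup T_j$ is a handlebody of genus two. So is its complement, because each boundary curve of a twice-punctured projective plane is primitive. This contradicts $g(M)>2$. By Lemma~\ref{seifert} all $a_j$ are therefore non-separable in $X$.

The handlebody $X$ faces $P$ with all $k_j=1$. After reflecting it faces $X$ with all $k_j=2$. By Proposition~\ref{stop} there is only one torus $T_1$, so $P$ is a bundle over the once-punctured Klein bottle. We consider the two conclusions of that proposition.

\medskip\noindent{\bf 1. case:} $X$ is a twisted $I$-bundle with horizontal boundary $F$.

\smallskip\noindent Killing $\pi_1(F)$ maps $\pi_1(M)$ onto a dihedral group of order $2d_1$. The image of $\pi_1(X)$ has order $2$. This contradicts the surjectivity of $\rho$.

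\medskip\noindent{\bf 2. case:} $X=H\cup T_2$, with $H$ a twisted $I$-bundle over a twice-punctured projective plane and $d_2\ge3$.

\smallskip\noindent The complement of $P$ is $H\cup T_1\cup T_2$. Apply Lemma~\ref{inject} to $H$, with both tori open and $k_1=k_2=2$. It gives a closed surface group $G$. The subtrees of $G$ and of $\pi_1(\partial P)$ have only one $H$-vertex in common, so $G\cap\pi_1(\partial P)=\pi_1(E)$. By Proposition~\ref{collar} and Lemma~\ref{good} we can move a collar $C$ of $E$ from $P$ to $H$ so that $P'=H\cup C$ is good. With $X'=\overline{P-C}$ we have a new decomposition of type $(*)$,
$$M=X'\cup P'\cup T_1\cup T_2 .$$
The handlebody $X'$ is a twisted $I$-bundle over a once-punctured Klein bottle with vertical annulus $X'\cap T_1$. So $a_1$ is non-separable in $X'$. If $a_2$ were primitive in $X'$, then $X'\cup T_2$ and $P'\cup T_1$ would form a Heegaard splitting of genus two. By Lemma~\ref{seifert}, $a_2$ is also non-separable in $X'$.

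In this decomposition the second conclusion of Proposition~\ref{stop} is impossible. It would force $E=X'\cap P'$, and then one of $a_1,a_2$ would be separable in $X'$.

We start with $N=P'\cup T_2$, which is isotopic to $V$. It faces $X'$ with $k_1=1$ and with $T_2$ closed. We reflect in $X'$ and then in $P'$. Now $N$ faces $X'$ with
$$(k_1,k_2)=(3,2).$$
Both tori are open, so Proposition~\ref{stop} forces $d_1=3$. We close $T_1$ and apply the proposition again. It shows that $X'$ is also a twisted $I$-bundle with vertical annulus $X'\cap T_2$. We reflect in this bundle. Now $N$ faces $P'$ with
$$(k_1,k_2)=(1,3).$$

Suppose that $d_2=3$. Close $T_2$ and attach one copy of $P'$ along all of its boundary except $P'\cap T_1$. What remains of the boundary is a copy of $\partial T_1$, and we attach $T_1$. We have built a closed connected manifold immersed in $M$, that is a covering. Its degree over $P'$ is $1+2+1=4$. Since $V$ lifts to it, $\rho$ is not onto.

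Suppose that $d_2\ge4$. We reflect in $P'$, and $N$ faces $X'$ with
$$(k_1,k_2)=(2,4).$$
Proposition~\ref{stop} forces $d_2=4$. We close $T_2$ and reflect in the first bundle structure of $X'$. Now $N$ faces $P'$ with $(k_1,k_2)=(3,1)$. Close $T_1$ and attach one copy of $P'$ and one of $T_2$. This gives a connected covering of degree $6$ to which $V$ lifts, and again $\rho$ is not onto.

All cases lead to a contradiction, and Theorem~\ref{main} is proved.\hfill$\Box$

\section{The corollaries}

\noindent{\em Proof of Corollary~\ref{finite}} By Theorem~\ref{main} such a manifold has volume at most $v_0$. By the theorem of J\o rgensen and Thurston \cite{Th}, the hyperbolic manifolds of volume at most $v_0$ arise by Dehn filling from finitely many.\epf

\noindent{\em Proof of Corollary~\ref{bridge}} A Heegaard splitting of genus two gives the presentation, and it gives the branched covering by \cite{BH}.\epf

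\noindent{\em Proof of Corollary~\ref{twofree}} A 2-generated subgroup that is not free has finite index, so Theorem~\ref{structure} applies. In its second case, remove from $W$ a neighborhood of a fibre of the $I$-bundle and add it to $V$. A surface with a disk removed collapses to the union of its old boundary and a graph. So what is left of $W$ is a handlebody, and $g(M)\le3$. For a closed base this is the splitting used in the examples of H. Rubinstein described in \cite{Sh}.\hfill$\Box$

\end{document}
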